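\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

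\title{The Kato square root estimate fails on a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kato square root problem asks whether the square root of a divergence form
elliptic operator has the same domain as its form. The answer is positive on
$\R^n$ and on domains with some uniform regularity. We show that for the Neumann
problem on a general bounded domain it is negative, even for constant
coefficients. In dimension $n\geqslant3$, a constant elliptic matrix has the
square root property on every bounded domain only if it is a complex multiple of
a Hermitian matrix. In the plane the property fails on a simply connected domain.
We first disprove the estimate for averages of a matrix weight built from small
rotations, and then realize these averages by differential operators.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Notation}

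\begin{list}{}{\setlength{\labelwidth}{55pt}\setlength{\leftmargin}{65pt}\setlength{\itemsep}{3pt}}
\item[$\C_+$] the half-plane $\{\re z>0\}$;
\item[$\zeta\cdot\zeta'$] the bilinear product $\sum_j\zeta_j\zeta_j'$;
\item[$\la\,\cdot\,,\cdot\,\ra$] a Hilbert space inner product, linear in the first argument;
\item[$\|\cdot\|$] a Hilbert space norm (for functions, the $L^2$ norm) or an operator norm;
\item[$a^*$] the conjugate transpose of a column $a$;
\item[$\1$] the vector with all entries equal to $1$;
\item[$\E$] the average over $x\in\{-1,1\}^m$;
\item[$\Var Y$] the total variation of a function $Y\colon(0,\infty)\to\C$;
\item[$|R|$] the Lebesgue measure of a set $R$.
\end{list}

\medskip
A \emph{domain} is a connected open set. A \emph{box} is a product of bounded open
intervals, and the direction of $x_n$ is called vertical. An operator $T$ is
\emph{accretive} if $\re\la Tu,u\ra\geqslant0$, and \emph{strictly accretive} if
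$T-c$ is accretive for some $c>0$.

\section{Introduction}

Let $\Omega\subset\R^n$ be open. A measurable complex $n\times n$ matrix function
$A$ is \emph{elliptic} if, for some $0<\kappa\leqslant1$,
\[
\re A\zeta\cdot\bar\zeta\geqslant\kappa|\zeta|^2,\qquad
|A\zeta|\leqslant\kappa^{-1}|\zeta|,\qquad \zeta\in\C^n .
\]
The form $\int_\Omega A\nabla u\cdot\overline{\nabla w}$ on $H^1(\Omega)$ defines a
maximal accretive operator $L=-\dv A\nabla$ in $L^2(\Omega)$, with the Neumann
(conormal) boundary condition. The \emph{square root property} is the identity
\begin{equation}\label{e:kato}
\Dom L^{1/2}=H^1(\Omega).
\end{equation}
For Hermitian $A$ it holds on every open set, by the spectral theorem. It therefore
holds also when $A$ is a constant complex multiple of a Hermitian matrix. The
non-self-adjoint case goes back to Kato \cite{K61} and Lions \cite{L}. For
abstract forms the answer was given in \cite{M}:

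\begin{theorem}[McIntosh]
There is a closed sectorial form in a Hilbert space whose domain differs from the
domain of the square root of the associated operator.
\end{theorem}

For differential operators the results went in the opposite direction. Identity
\eqref{e:kato} was proved on $\R$ in \cite{CMM}, on open subsets of $\R$ in
\cite{AT92}, on $\R^n$ in \cite{AHLMT}, and on strongly Lipschitz domains in
\cite{AT03}. Mixed boundary conditions and rougher sets were treated in
\cite{AKM,EHT}. The most general result we know is that of \cite{BEH}, which
contains the following statement.

\begin{theorem}[Bechtel, Egert, Haller-Dintelmann]
If $\Omega$ is a bounded $(\e,\delta)$-domain in the sense of Jones, then
\eqref{e:kato} holds for every elliptic $A$.
\end{theorem}

Whether \eqref{e:kato} requires any hypothesis on $\Omega$ has, to our knowledge,
remained open: we know of no earlier pair $(\Omega,A)$ for which it fails. We show
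that a hypothesis is needed even when $A$ is constant.

\begin{theorem}\label{t:space}
Let $n\geqslant3$, and let $A$ be a constant elliptic matrix which is not a complex
multiple of a Hermitian matrix. Then there is a bounded domain $\Omega\subset\R^n$
such that neither of the spaces $\Dom L^{1/2}$ and $H^1(\Omega)$ contains the other.
\end{theorem}

\begin{theorem}\label{t:plane}
Let $n=2$, and let $A$ be a constant elliptic matrix such that the numbers
$A\xi\cdot\xi$, $\xi\in\R^2\setminus\{0\}$, do not all have the same argument. Then
the same conclusion holds for a bounded simply connected domain $\Omega\subset\R^2$.
\end{theorem}

Thus for $n\geqslant3$ the constant matrices that satisfy \eqref{e:kato} on all
bounded domains are exactly those covered by the spectral theorem.
Theorem~\ref{t:space} applies to every real nonsymmetric elliptic $A$, and in
particular to the Laplacian with an oblique boundary condition.
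Theorem~\ref{t:plane} applies to $-\partial_1^2-e^{i\alpha}\partial_2^2$ for any
$0<\alpha<\pi/2$. Our domains are polyhedral away from one boundary point. We do
not settle the Dirichlet problem, or the case of real coefficients in the plane.

Our matrix example uses one step from the counterexample of Nazarov, Petermichl, \v Skreb and Treil
\cite{NPST} to the convex body Carleson embedding theorem. They split a very
eccentric matrix into two slightly rotated pieces. The rotations cancel to first
order in the plain average, but a bounded scalar factor $\f$ placed inside the
average uncovers them. We take tensor products of this splitting and let $\f$ play
the part of a complex conductivity. As in \cite{NPST}, which follows \cite{CT} here,
the conclusion is drawn by varying an auxiliary parameter. In the plane a
similar cancellation appears, with rotations accumulating along a tree.

Several other ideas are borrowed. Lacunary eigenvalues produce a triangular
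truncation already in \cite{M}. Our passage from a matrix to functions on a sphere
is a bounded analogue of the passage to Ornstein--Uhlenbeck operators in \cite{MN}.
Rooms joined by thin passages are a classical source of examples for the Neumann
Laplacian, see \cite{HSS}, and Colin de Verdi\`ere \cite{CdV} used thin domains to
imitate weighted graphs.

\section{Discussion of definitions}

From now on $A$ is constant. We use standard facts about square roots, for which
see \cite[Chapter V, \S3]{Kbook} and \cite{H}. If $T$ is maximal accretive and
strictly accretive, then
\begin{equation}\label{e:root}
T^{-1/2}=\frac2\pi\int_0^\infty(t^2+T)^{-1}\,dt,
\end{equation}
and $(T^*)^{1/2}=(T^{1/2})^*$. The space $\Dom L^{1/2}$ is the range of
$(1+L)^{-1/2}$. Put
\[
\cR(\Omega,A)=\sup_{\|f\|=1}\|(1+L)^{-1/2}f\|_{H^1(\Omega)},
\]
the $H^1$ norm of a function outside $H^1$ being $+\infty$.

If $\Dom L^{1/2}\subset H^1(\Omega)$, then $\cR(\Omega,A)<\infty$ by the closed
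graph theorem. If $H^1(\Omega)\subset\Dom L^{1/2}$, the same theorem gives, for
$u\in\Dom L^*$,
\[
\kappa\|u\|_{H^1}^2\leqslant\re\la(1+L^*)^{1/2}u,(1+L)^{1/2}u\ra
\leqslant C\|(1+L^*)^{1/2}u\|\,\|u\|_{H^1},
\]
and so $\cR(\Omega,A^*)<\infty$ by density. Our goal is therefore a domain with
\begin{equation}\label{e:goal}
\cR(\Omega,A)=\cR(\Omega,A^*)=\infty .
\end{equation}

For a bounded strictly accretive operator $T$ the corresponding quantity is
\[
\cK(T)=\sup\{\re\la Tu,u\ra:\ u=T^{-1/2}f,\ \|f\|=1\}.
\]
It is continuous on strictly accretive matrices, and it does not increase under
restriction to a finite-dimensional invariant subspace. Also $\cK(\rho T)=\cK(T)$
for $\rho>0$. Hence, for a matrix $T$,
\begin{equation}\label{e:scale}
\cK(1+\rho T)=\cK(\rho^{-1}+T)\to\cK(T)\qquad\text{as }\rho\to\infty .
\end{equation}

Next we describe the finite objects that our domains imitate. Let $G=(0,1)^{n-1}$.
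A \emph{plate} is a set which, after a translation and a permutation of
coordinates, equals $G\times(0,t)$ with $t$ small. In these coordinates, with
$A=(a_{jk})$, define a functional $\gamma$ and a matrix $B$ on $\C^{n-1}$ by
\begin{equation}\label{e:B}
\gamma\xi=-a_{nn}^{-1}\sum_{j<n}a_{nj}\xi_j,\qquad A(\xi,\gamma\xi)=(B\xi,0).
\end{equation}
Then $\re B\xi\cdot\bar\xi\geqslant\kappa|\xi|^2$, and $B^{-1}$ is the upper left
block of $A^{-1}$.

A \emph{cell} consists of a choice of the thin direction and of $p\geqslant2$
\emph{contacts} $\Gamma_1,\dots,\Gamma_p$. These are disjoint closed
$(n-2)$-dimensional cubes lying inside faces of $G$. For $n=2$ they are the two
endpoints of $G$. Given $v\in\C^p$, the Lax--Milgram lemma provides a unique
$h_v\in H^1(G)$ which equals $v_j$ on $\Gamma_j$ and satisfies
$\int_GB\nabla h_v\cdot\overline{\nabla\omega}=0$ for all $\omega\in H^1(G)$
vanishing on the contacts. The \emph{response matrix} $\Lambda$ of the cell is
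defined by
\begin{equation}\label{e:Lambda}
\la\Lambda v,v'\ra=\int_GB\nabla h_v\cdot\overline{\nabla\omega}
\qquad\text{for any }\omega\in H^1(G)\text{ with }\omega=v_j'\text{ on }\Gamma_j .
\end{equation}
Clearly $\Lambda\1=\Lambda^*\1=0$, and $\la\Lambda v,v\ra\in\C_+$ unless $v$ is
constant.

A \emph{network} has vertices $1,\dots,M$ with masses $\mu_i>0$, and finitely many
cells. The cell with index $g$ has a response matrix $\Lambda_g$, a weight $c_g>0$,
and a map $\iota_g$ that assigns a vertex to each contact. We require that the cells
connect all the vertices. The operator of the network is the accretive operator
$\sT$ on $\ell^2(\mu)$ given by
\begin{equation}\label{e:net}
\la\sT u,y\ra=\sum_gc_g\la\Lambda_g(u\circ\iota_g),\,y\circ\iota_g\ra .
\end{equation}
It does not change if all masses and weights are multiplied by one positive number.

Finally, a \emph{layout} of a network consists of the following disjoint sets,
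defined for all small $\eta>0$.
\begin{enumerate}
\item \emph{Rooms} $R_i$, independent of $\eta$. Each is a connected finite union of
boxes, and $|R_i|=\mu_i$.
\item For each $g$, a plate $G\times(0,\eta c_g)$, in coordinates independent of
$\eta$. Its $j$th contact face $\Gamma_j\times(0,\eta c_g)$ lies in a face of one
of the boxes forming the room $R_{\iota_g(j)}$.
\item A \emph{tube}, that is, a box of height $1$ whose horizontal section is a cube
of measure $\eta^2$. Its top face lies in the bottom face of a box of $R_1$, and
all rooms and plates lie above this level.
\end{enumerate}
The closures of these sets may meet only along the faces just named. The
\emph{block} $\cB_\eta$ is the union of the sets and of the relative interiors of
these faces. It is a domain, bounded uniformly in $\eta$. An open set $\Omega$
\emph{carries} a block $\cB$ if $\cB\subset\Omega$ and $\Omega\cap\partial\cB$ is
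the open bottom face of the tube.

\section{Proofs}

We begin with an example for matrices. We then show that the domain can inherit any
lower bound valid for a network with a layout. The two theorems follow once suitable
networks are found.

\subsection{Failure of the estimate for averages of a matrix weight}

\begin{proposition}\label{p:matrix}
Let $\lambda_1,\lambda_2\in\C_+$, $\lambda_1/\lambda_2\notin\R$, and let $K>0$.
There are finitely many unit vectors $a_e$ spanning some $\C^N$, and numbers $c_e>0$
and $\lambda(e)\in\{\lambda_1,\lambda_2\}$, such that
\[
T=\sum_ec_e\lambda(e)\,a_ea_e^*\qquad\text{satisfies}\qquad\cK(T)>K.
\]
\end{proposition}

\subsubsection{Overview of the construction}
Let $a_\pm=(1,\pm\delta)$, written as columns. Up to normalization, the basic step
of \cite{NPST} in the rank one case is
\[
\frac{a_+a_+^*+a_-a_-^*}2=\begin{pmatrix}1&0\\0&\delta^2\end{pmatrix},\qquad
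\frac{a_+a_+^*-a_-a_-^*}2=\begin{pmatrix}0&\delta\\ \delta&0\end{pmatrix}.
\]
The plain average sees the rotation only through $\delta^2$, while the signed average
has entries of size $\delta$. We multiply $m$ such steps tensorially, with rapidly
decreasing angles. The factor $\f$ will contribute $m^{-1/2}$ at each step. These
contributions add up in squares in the size of $\f$, but they add up linearly in the
square root.

\subsubsection{The weight}
Let $m\geqslant2$, $N=2^m$ and $0<\e<1$. For $x\in\{-1,1\}^m$ put
\[
a(x)=\bigotimes_{j=1}^m\bigl(1,\ x_j\e^{2^{j-1}}\bigr),\qquad W(x)=a(x)a(x)^* .
\]
Label the coordinates by $k=\sum_jk_j2^{j-1}$, where $k_j\in\{0,1\}$. Then
$a(x)_k=\e^kw_k(x)$, where $w_k=\prod_jx_j^{k_j}$ are the Walsh functions. Hence
\[
\E W=D^2,\qquad D=\diag(d_k),\quad d_k=\e^k .
\]
Let $\theta=\arctan(m^{-1/2})$ and $\f(x)=\exp(i\theta\sum_jx_j)$. Then
$\E\f W=DSD$, where
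\[
S_{kl}=\E\f w_kw_l=\prod_{j=1}^ms_{k_jl_j},\qquad
s_{00}=s_{11}=\cos\theta,\quad s_{01}=s_{10}=i\sin\theta .
\]
For $|z|<1$ define $T_z=\E(1+z\f)W=D^2+zDSD$. Since $|\f|=1$, we have
$\re\la T_zu,u\ra\geqslant(1-|z|)\|Du\|^2$. By \eqref{e:root}, the matrix
$T_z^{-1/2}$ is holomorphic in $z$, and its derivative $X$ at $z=0$ has entries
\begin{equation}\label{e:X}
X_{kl}=-\frac2\pi\int_0^\infty\frac{d_kS_{kl}d_l\,dt}{(t^2+d_k^2)(t^2+d_l^2)}
=-\frac{S_{kl}}{d_k+d_l}.
\end{equation}

\subsubsection{The blow-up}
By \eqref{e:X}, $(DX)_{kl}\to-\frac12(1+\sgn(l-k))S_{kl}$ as $\e\to0$. We test this
limit on the unit vector $y=\bigotimes_j2^{-1/2}(1,i)$. The number
$S_{kl}y_l\bar y_k$ is a product over the digits. The $j$th factor equals
$\frac12\cos\theta$ if $k_j=l_j$, equals $-\frac12\sin\theta$ if $k_j<l_j$, and equals
$\frac12\sin\theta$ if $k_j>l_j$. Thus $\sum_{k,l}S_{kl}y_l\bar y_k=\cos^m\theta$.

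In the sum with $\sgn(l-k)$, group the pairs $k\ne l$ according to the highest digit
in which they differ. This digit contributes $-\sin\theta$, and every other digit
contributes $\cos\theta$. Therefore
\[
\lim_{\e\to0}\la DXy,y\ra
=\tfrac12\bigl(m\sin\theta\cos^{m-1}\theta-\cos^m\theta\bigr)
=\tfrac12(\sqrt m-1)\Bigl(1+\frac1m\Bigr)^{-m/2}>\frac{\sqrt m-1}4 .
\]
Fix $\e$ so that $\|DX\|\geqslant(\sqrt m-1)/4$.

Put $\lambda_0=\lambda_1+\lambda_2$. Choose $r\in(0,1)$, depending only on
$\lambda_1,\lambda_2$, so that the disc $\{\lambda_0(1+\zeta):|\zeta|\leqslant r\}$
lies in the open cone spanned by $\lambda_1$ and $\lambda_2$. Let $c_0>0$ be the
minimum of the real part on this disc. By Cauchy's estimate there is $z$ with
$|z|=r$ and
\[
\|DT_z^{-1/2}\|\geqslant r(\sqrt m-1)/4 .
\]
Each number $\lambda_0(1+z\f(x))$ is a positive combination of $\lambda_1$ and
$\lambda_2$, so $T=\lambda_0T_z$ has the required form. Moreover,
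$\re\la Tu,u\ra\geqslant c_0\|Du\|^2$ and $T^{-1/2}=\lambda_0^{-1/2}T_z^{-1/2}$.
Hence
\[
\cK(T)\geqslant\frac{c_0r^2}{16|\lambda_0|}(\sqrt m-1)^2,
\]
which exceeds $K$ for large $m$. \qed

\subsection{From networks to domains}

\begin{proposition}\label{p:transfer}
Suppose that for every $K$ there is a network for $A$ which has a layout and
satisfies $\cK(1+\sT)>K$. Suppose that the same is true for $A^*$. Then
\eqref{e:goal} holds for a bounded domain $\Omega$. If all the blocks are simply
connected, so is $\Omega$.
\end{proposition}

\subsubsection{Approximate solutions}
Fix a network with a layout. Let $\eta$ run through a sequence tending to $0$, and
let $\Omega_\eta$ be arbitrary open sets carrying $\cB_\eta$. On $H^1(\Omega_\eta)$
put
\[
\fa_\eta(U,w)=\eta^{-1}\int_{\Omega_\eta}A\nabla U\cdot\overline{\nabla w},\qquad
\|w\|_\eta^2=\|w\|^2+\eta^{-1}\|\nabla w\|^2,
\]
and let $L_\eta$ be the operator of the form $\fa_\eta$. Let
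$J\colon\ell^2(\mu)\to L^2(\Omega_\eta)$ be the isometry for which $Ju=u_i$ on $R_i$
and $Ju=0$ outside the rooms.

\begin{lemma}\label{l:approx}
For every $u\in\ell^2(\mu)$ there are $U_\eta\in H^1(\Omega_\eta)$ such that
\begin{equation}\label{e:approx}
\|U_\eta-Ju\|\to0,\qquad
\sup_{\|w\|_\eta\leq1}|\fa_\eta(U_\eta,w)-\la J\sT u,w\ra|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $U_\eta=u_i$ on $R_i$. Along the tube let $U_\eta$ pass linearly from $u_1$ to
$0$, and put $U_\eta=0$ outside the block. On the plate $g$, with coordinates
$(x',x_n)\in G\times(0,\eta c_g)$, put
\[
U_\eta=h_g(x')+x_n\psi_\eta(x'),\qquad h_g=h_{u\circ\iota_g}.
\]
Here $\psi_\eta\in C_c^\infty(G)$ tends to $\gamma\nabla h_g$ in $L^2(G)$, so slowly
that $\eta\|\nabla\psi_\eta\|\to0$. The traces match on all the faces, so
$U_\eta\in H^1(\Omega_\eta)$. Clearly $\|U_\eta-Ju\|\to0$.

Let $\|w_\eta\|_\eta\leqslant1$, so that $\|\nabla w_\eta\|\leqslant\sqrt\eta$. By
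\eqref{e:B}, the field $A\nabla U_\eta$ differs from $(B\nabla h_g,0)$ by
$o(\sqrt\eta)$ in the $L^2$ norm of the plate. On the tube, $\nabla U_\eta$ has $L^2$
norm $O(\eta)$. Denoting by $\omega_{\eta,g}(x')$ the average of $w_\eta$ across the
thickness of the plate, we get
\begin{equation}\label{e:plates}
\fa_\eta(U_\eta,w_\eta)
=\sum_gc_g\int_GB\nabla h_g\cdot\overline{\nabla\omega_{\eta,g}}+o(1).
\end{equation}
The gradients $\nabla\omega_{\eta,g}$ are bounded in $L^2(G)$. The averages
$y_{\eta,i}$ of $w_\eta$ over the rooms are bounded too.

Consider a contact face $F=\Gamma_j\times(0,\eta c_g)$, and let $i=\iota_g(j)$. Fix
$q>2$ such that the trace operator maps $H^1$ of a box into $L^q$ of its boundary.
The Poincar\'e inequality holds in $R_i$, since $R_i$ is a connected finite union of
boxes. As $F$ has measure $O(\eta)$, H\"older's inequality gives
\[
\int_{\Gamma_j}|\omega_{\eta,g}-y_{\eta,i}|^2
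\leqslant\frac C\eta\int_F|w_\eta-y_{\eta,i}|^2
\leqslant C\eta^{-2/q}\|\nabla w_\eta\|^2\leqslant C\eta^{1-2/q}\to0 .
\]
In particular, the functions $\omega_{\eta,g}$ are bounded in $H^1(G)$.

Every subsequence thus has a further subsequence along which $y_\eta\to y$ and
$\omega_{\eta,g}\to\omega_g$ weakly in $H^1(G)$ for all $g$. By the last estimate,
$\omega_g=y_{\iota_g(j)}$ on $\Gamma_j$. By \eqref{e:Lambda} and \eqref{e:net}, the
right side of \eqref{e:plates} tends to $\la\sT u,y\ra$. This is also the limit of
$\la J\sT u,w_\eta\ra=\la\sT u,y_\eta\ra$, and the lemma follows.
\end{proof}

\subsubsection{Square roots}
Let $f\in\ell^2(\mu)$ and $s\geqslant1$. Apply the lemma to $u=(s+\sT)^{-1}f$, and
put $V_\eta=U_\eta-(s+L_\eta)^{-1}Jf$. By \eqref{e:approx},
\[
|s\la V_\eta,w\ra+\fa_\eta(V_\eta,w)|\leqslant o(1)\|w\|_\eta .
\]
Taking $w=V_\eta$ we see that $\|V_\eta\|_\eta\to0$. Thus
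$\|(s+L_\eta)^{-1}Jf-J(s+\sT)^{-1}f\|\to0$. This norm is at most $2\|f\|/s$, so
\eqref{e:root} and dominated convergence give
\begin{equation}\label{e:conv}
\|(1+L_\eta)^{-1/2}Jf-J(1+\sT)^{-1/2}f\|\to0 .
\end{equation}

Now choose a unit vector $f$ such that $u=(1+\sT)^{-1/2}f$ satisfies
\[
\cE:=\re\la(1+\sT)u,u\ra=\cK(1+\sT).
\]
For the functions $U_\eta$ that correspond to this $u$, the lemma gives
\begin{equation}\label{e:res}
|\la U_\eta,w\ra+\fa_\eta(U_\eta,w)-\la J(1+\sT)u,w\ra|\leqslant o(1)\|w\|_\eta .
\end{equation}
Taking $w=U_\eta$ we obtain $\limsup\|U_\eta\|_\eta^2\leqslant\cE/\kappa$. Next take
$w=w_\eta:=(1+L_\eta)^{-1/2}Jf$, assuming that this function is in $H^1$. By
\eqref{e:conv} and \eqref{e:res},
\[
\cE-o(1)\leqslant|\la J(1+\sT)u,w_\eta\ra|
\leqslant\bigl(\kappa^{-3/2}\cE^{1/2}+o(1)\bigr)\|w_\eta\|_\eta .
\]
So, whether or not $w_\eta\in H^1$,
\begin{equation}\label{e:lower}
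\liminf\|w_\eta\|_\eta^2\geqslant\kappa^3\cK(1+\sT).
\end{equation}

\subsubsection{Gluing}
The dilation by $\sqrt\eta$ turns $L_\eta$ into the operator $L$ on
$\sqrt\eta\,\Omega_\eta$, and $\|\cdot\|_\eta$ into the usual $H^1$ norm. The
sequences in \eqref{e:lower} were arbitrary. Hence, for all sufficiently small
$\eta$, \emph{every} open set $\Omega$ carrying a translate of $\sqrt\eta\,\cB_\eta$
satisfies
\begin{equation}\label{e:every}
\cR(\Omega,A)^2\geqslant\tfrac12\kappa^3\cK(1+\sT).
\end{equation}
The diameter of $\sqrt\eta\,\cB_\eta$ tends to $0$ with $\eta$.

Let $\Omega_0=(0,1)^{n-1}\times(-1,0)$. Choose disjoint balls centered on its open top
face and shrinking to a point. For each $k$ take a network with $\cK(1+\sT)>k$, using
$A$ for even $k$ and $A^*$ for odd $k$. Place a translate of its block
$\sqrt\eta\,\cB_\eta$ in the $k$th ball, with the bottom face of the tube on the top
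face of $\Omega_0$. Here $\eta$ is taken so small that the block fits and
\eqref{e:every} holds, with $A^*$ in place of $A$ for odd $k$.

Let $\Omega$ be the union of $\Omega_0$, the blocks, and the open bottom faces of the
tubes. It is a bounded domain that carries all the blocks, so \eqref{e:goal} holds.
A loop in $\Omega$ meets only finitely many blocks, each attached along a single
face. This gives the last assertion of the proposition. \qed

\subsection{Failure in dimensions three and higher: proof of Theorem \ref{t:space}}

\subsubsection{Choice of a cell}
We claim that, after a rotation of coordinates, the matrix $B$ in \eqref{e:B} is not
a complex multiple of a Hermitian matrix. Otherwise the compression of $A^{-1}$ to
each real hyperplane is $e^{i\alpha}$ times a Hermitian form. Modulo $\pi$, the
number $\alpha$ is the argument of $A^{-1}\xi\cdot\xi\ne0$, for any nonzero real $\xi$
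in the hyperplane. Since $n\geqslant3$, any two real vectors lie in a common
hyperplane. So one $\alpha$ serves for all hyperplanes, and $e^{-i\alpha}A^{-1}$ is
Hermitian. This contradicts the hypothesis.

We fix such coordinates. They serve for $A^*$ as well, so it suffices to construct
the networks for $A$.

\begin{lemma}\label{l:cell}
There are a cell, thin in the direction $x_n$, and vectors $v^1,v^2\in\C^p$ with
unimodular entries, such that the numbers $\lambda_\nu=\la\Lambda v^\nu,v^\nu\ra$,
$\nu=1,2$, lie in $\C_+$ and $\lambda_1/\lambda_2\notin\R$.
\end{lemma}

\begin{proof}
Divide $G$ into cubes of side $\tau$. In each face of these cubes that lies on
$\partial G$, take as a contact the concentric cube of side $\tau/3$. Let $x^j$ be
the center of $\Gamma_j$. For $\xi\in\C^{n-1}$ put $\ell(x)=\xi\cdot x$ and
$v(\xi)=(\ell(x^j))_j$. We first show that $\nabla h_{v(\xi)}\to\xi$ in $L^2(G)$ as
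$\tau\to0$.

Take cut-off functions $\chi_j$ with disjoint supports of diameter $O(\tau)$, such
that $\chi_j=1$ on $\Gamma_j$ and $|\nabla\chi_j|\leqslant C/\tau$. The function
$\ell_\tau=\ell-\sum_j\chi_j\,(\ell-\ell(x^j))$ has contact values $v(\xi)$, and
$\|\nabla\ell_\tau-\xi\|\leqslant C\sqrt\tau$. The function
$\omega=h_{v(\xi)}-\ell_\tau$ vanishes on the contacts. The trace and Friedrichs
inequalities, rescaled to each boundary cube, give
$\|\omega\|_{L^2(\partial G)}\leqslant C\sqrt\tau\|\nabla\omega\|$. By the divergence
theorem,
\[
\kappa\|\nabla\omega\|^2
\leqslant\Bigl|\int_GB\nabla\ell_\tau\cdot\overline{\nabla\omega}\Bigr|
\leqslant C\sqrt\tau\|\nabla\omega\|+C\int_{\partial G}|\omega|
\leqslant C\sqrt\tau\|\nabla\omega\| .
\]
This proves the convergence. Consequently
$\la\Lambda v(\xi),v(\xi')\ra\to B\xi\cdot\bar\xi'$. The complex multiples of
Hermitian matrices form a closed set, so we can fix $\tau$ for which $\Lambda$ is not
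such a multiple.

Suppose that $\la\Lambda v,v\ra\in e^{i\alpha}\R$ for all $v$ with unimodular entries.
Then the quadratic form of $\Theta=e^{-i\alpha}\Lambda-e^{i\alpha}\Lambda^*$ vanishes
on the torus. Taking Fourier coefficients shows that $\Theta$ is diagonal. As
$\Theta\1=0$, we get $\Theta=0$, a contradiction. So two of the values
$\la\Lambda v,v\ra$ are linearly independent over $\R$. Being nonzero, they lie in
$\C_+$.
\end{proof}

\subsubsection{From the matrix to a network}
Given $K$, apply Proposition~\ref{p:matrix} with these $\lambda_1,\lambda_2$. By
\eqref{e:scale} we may multiply the numbers $c_e$ by a large constant and assume that
$\cK(1+T)>K$. For each $e$ let $v^e$ be the vector $v^\nu$ with
$\lambda_\nu=\lambda(e)$, and define the unitary matrices
\[
Q_{e,j}=I+(v^e_j-1)a_ea_e^*,\qquad j=1,\dots,p .
\]
We have $Q_{e,l}^*Q_{e,j}=I-a_ea_e^*+\bar v^e_lv^e_j\,a_ea_e^*$ and
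$\sum_{j,l}\Lambda_{lj}=0$. Therefore
\begin{equation}\label{e:Q}
\sum_ec_e\sum_{j,l}\Lambda_{lj}Q_{e,l}^*Q_{e,j}=T .
\end{equation}

Let $\sigma$ be the invariant probability measure on the unit sphere of $\C^N$. The
operators $(U_{e,j}F)(\xi)=F(Q_{e,j}^*\xi)$ are unitary in $L^2(\sigma)$. Put
$\cT=\sum_ec_e\sum_{j,l}\Lambda_{lj}U_{e,l}^*U_{e,j}$. Its form is
\begin{equation}\label{e:sphere}
\la\cT F,F'\ra=\sum_ec_e\int
\bigl\la\Lambda\,(F(Q_{e,j}^*\xi))_j,\ (F'(Q_{e,j}^*\xi))_j\bigr\ra\,d\sigma(\xi),
\end{equation}
so $\cT$ is bounded and accretive. The map taking $u\in\C^N$ to the function
$\sqrt N\,\xi^*u$ is an isometry which intertwines $Q_{e,j}$ with $U_{e,j}$, and
$Q_{e,j}^*$ with $U_{e,j}^*$. By \eqref{e:Q} it intertwines $T$ with $\cT$. Hence
$\cK(1+\cT)>K$.

Partition the sphere into Borel sets $P_1,\dots,P_M$ of positive measure, and let $E$
be the corresponding conditional expectation. As the mesh tends to $0$, the uniformly
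bounded accretive operators $E\cT E$ converge strongly to $\cT$. So do their
resolvents, and \eqref{e:root} gives
\[
(1+E\cT E)^{-1/2}EF\to(1+\cT)^{-1/2}F,\qquad F\in L^2(\sigma).
\]
Thus for a fine partition the restriction $\sT$ of $E\cT E$ to the range of $E$
satisfies $\cK(1+\sT)>K$.

By \eqref{e:sphere}, $\sT$ has the form \eqref{e:net}. The masses are
$\mu_i=\sigma(P_i)$. There is one cell for each map
$\iota\colon\{1,\dots,p\}\to\{1,\dots,M\}$, with response matrix $\Lambda$ and weight
\[
c_\iota=\sum_ec_e\,\sigma\{\xi:\ Q_{e,j}^*\xi\in P_{\iota(j)}\text{ for all }j\}.
\]
We increase all these weights slightly. They become positive, the network becomes
connected, and the inequality $\cK(1+\sT)>K$ persists by continuity.

\subsubsection{The layout}
Number the cells by $g=1,2,\dots$ and place the plates at $G\times(g,g+\eta c_g)$.
Let $C_j\subset\R^{n-1}\setminus\overline G$ be the open cube having $\Gamma_j$ as a
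face. The boxes $C_{g,j}=C_j\times(g-\frac14,g+\frac14)$ have disjoint closures.
Take also half-infinite horizontal boxes $X_1,\dots,X_M$ with disjoint closures, far
from the plates, with the bottom of $X_1$ lower than everything else.

Join each $C_{g,j}$ to $X_{\iota_g(j)}$ by a polygonal arc. Let the arc stay above the
bottom of $X_1$, and let it avoid the closures of the other boxes and the sets
$\overline G\times[g'-\frac14,g'+\frac14]$. Since $n\geqslant3$, the arcs can be chosen
disjoint. Cover them by finitely many small cubes. The room $R_i$ is the union of
$X_i$ and of the cubes and boxes joined to it. Here $X_i$ is cut off so far out that
$|R_i|=V\mu_i$, with one large constant $V$ for all $i$.

Multiply all masses and weights by $V$, and attach the tube under $X_1$. This is a
layout. Proposition~\ref{p:transfer} now proves the theorem. \qed

\subsection{Failure in the plane: proof of Theorem \ref{t:plane}}

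\subsubsection{Overview of the construction}
In some orthonormal basis we have $a_{11}/a_{22}\notin\R$. Otherwise every diagonal
entry in every orthonormal basis would have the argument of the trace of $A$,
contrary to the hypothesis. We fix such a basis, which serves for $A^*$ too.

A cell is now an edge, with response matrix
$\lambda\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$. By \eqref{e:B},
$\lambda$ equals $\lambda_1=\det A/a_{22}$ for a horizontal plate and
$\lambda_2=\det A/a_{11}$ for a vertical one. Both numbers lie in $\C_+$, and
\[
\alpha:=|\arg(\lambda_1/\lambda_2)|\in(0,\pi).
\]
The product of $\lambda$ and the weight of an edge is called its \emph{conductance}.

The network must now be planar, and we take a tree. With it we associate a curve $Y$
in $\C$. Each new generation of the tree lays many small copies of the previous curve
along a circular arc, as in the von Koch construction. The rotations of the copies
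cancel in the chord $\int Y'$. They do not cancel in $\int\f Y'$ for a suitable
bounded $\f$, and the square root estimate would control all such integrals.

\subsubsection{Trees}
Consider a finite rooted tree whose root has a single edge, of conductance $\lambda$.
Call the other end of this edge the \emph{top vertex}. Give positive masses to the
vertices other than the root. Let $T$ be the operator defined by \eqref{e:net} on
functions vanishing at the root. It is strictly accretive, and $T^*$ is obtained from
$T$ by complex conjugation. Put
\[
Y(s)=s\la T(s+T)^{-1}\1,\1\ra,\qquad s>0,
\]
where $\1$ equals $1$ at all vertices except the root. Then $Y(0+)=0$ and
$Y(\infty)=\la T\1,\1\ra=\lambda$.

The function $u_s=T(s+T)^{-1}\1$, extended by the value $1$ at the root, has a simple
meaning. It is the unique potential equal to $1$ at the root which satisfies
Kirchhoff's law when each other vertex $i$ leaks the current $s\mu_iu_s(i)$. The total
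leak $Y(s)$ is the current through the root edge.

Let the top vertex have mass $\mu$ and potential $u$, and let $Y_j$ be the functions
of the subtrees rooted at it. These subtrees draw the currents $Y_ju$. So
$Y=\lambda(1-u)=Zu$, where $Z(s)=s\mu+\sum_jY_j(s)$. Eliminating $u$ gives
\begin{equation}\label{e:rec}
Y=\frac{\lambda Z}{\lambda+Z}.
\end{equation}

\begin{lemma}\label{l:tree}
Let $\{\lambda,\lambda'\}=\{\lambda_1,\lambda_2\}$. Suppose that a tree with root
conductance $\lambda$ has $\Var Y>\rho|\lambda|$. Then there is a tree with root
conductance $\lambda'$, obtained by attaching rescaled copies of the given tree to a
new top vertex, whose function $\widetilde Y$ satisfies
\[
\Var\widetilde Y>\rho\,\frac{\alpha}{\sin\alpha}\,|\lambda'| .
\]
\end{lemma}

\begin{proof}
Choose $0<s_0<\dots<s_L$ such that $V:=\sum_l|Y(s_l)-Y(s_{l-1})|>\rho|\lambda|$. Let $k$
be a large integer and let $t>0$ be small. Take $k^2$ copies of the tree, indexed by
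$0\leqslant j<k^2$. In the $j$th copy multiply the conductances by $1/k$ and the masses
by $t^j/k$. Give the new top vertex the mass $t^{k^2}$. By \eqref{e:rec},
\[
\widetilde Y=\frac{\lambda'Z}{\lambda'+Z},\qquad
Z(s)=st^{k^2}+\frac1k\sum_jY(t^js).
\]
As $t\to0$ we have $Z(t^{-j}s_l)\to Z_{j,l}:=(j\lambda+Y(s_l))/k$, and the intervals
$[t^{-j}s_0,t^{-j}s_L]$ become disjoint. Therefore
\[
\liminf_{t\to0}\Var\widetilde Y\geqslant
\sum_{l=1}^L|Y(s_l)-Y(s_{l-1})|\ \frac1k\sum_{j<k^2}
\frac{|\lambda'|^2}{|\lambda'+Z_{j,l}|\,|\lambda'+Z_{j,l-1}|}.
\]
The inner sums are Riemann sums. As $k\to\infty$, the right side tends to
\[
V\int_0^\infty\frac{|\lambda'|^2\,d\tau}{|\lambda'+\tau\lambda|^2}
=V\,\frac{|\lambda'|}{|\lambda|}\int_0^\infty\frac{d\tau}{1+2\tau\cos\alpha+\tau^2}
=V\,\frac{|\lambda'|}{|\lambda|}\,\frac{\alpha}{\sin\alpha}.
\]
It remains to choose $k$ large and then $t$ small.
\end{proof}

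Start with a single edge, for which $\Var Y\geqslant|\lambda|$, and iterate the lemma.
Since $\alpha/\sin\alpha>1$, we get trees with root conductance $\lambda=\lambda_2$
and arbitrarily large $\Var Y$. In these trees vertical and horizontal edges alternate
from one generation to the next.

\subsubsection{The blow-up}
We have $Y'(s)=\la T^2(s+T)^{-2}\1,\1\ra$. For a measurable $\f$ with
$|\f|\leqslant1$, the function
\[
F(\zeta)=\int_0^\infty\f(s)\frac{\zeta}{(s+\zeta)^2}\,ds
\]
is holomorphic in $\C_+$. It is bounded there by $\pi/2$, because
$|s+\zeta|^2\geqslant s^2+|\zeta|^2$. Von Neumann's inequality for accretive operators
\cite[Section 7.1]{H} states that $\|F(T)\|\leqslant\sup_{\C_+}|F|$. Since
$\int\f Y'\,ds=\la F(T)T^{1/2}\1,(T^*)^{1/2}\1\ra$, taking the supremum over $\f$ gives
\[
\Var Y\leqslant\frac\pi2\|T^{1/2}\1\|\,\|(T^*)^{1/2}\1\|
=\frac\pi2\|(T^*)^{1/2}\1\|^2 .
\]

Let $\|f\|=1$ and $u=T^{-1/2}f$, and let $u_{\rm top}$ be the value of $u$ at the top
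vertex. Then
\[
\la f,(T^*)^{1/2}\1\ra=\la Tu,\1\ra=\lambda u_{\rm top},\qquad
(\re\lambda)|u_{\rm top}|^2\leqslant\re\la Tu,u\ra\leqslant\cK(T).
\]
Thus
\[
\Var Y\leqslant\frac{\pi|\lambda|^2}{2\re\lambda}\,\cK(T),
\]
and $\cK(T)$ is arbitrarily large for our trees. By \eqref{e:scale}, after multiplying
all conductances by a large number, $\cK(1+T)$ is as large as we wish.

Now make the root an ordinary vertex, numbered $1$, with mass $\mu_1$. This gives a
network. In the orthonormal basis of normalized point masses, its operator $\sT$ tends
to $0\oplus T$ as $\mu_1\to\infty$. So $\cK(1+\sT)$ is arbitrarily large as well.

\subsubsection{The layout}
We draw the subtrees by induction. A subtree with a horizontal root edge is drawn so
that the plate of this edge runs from $x_1=0$ to $x_1=1$ and everything else lies in
$\{x_1\geqslant1\}$. For a vertical root edge we interchange the coordinates.

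Suppose that the root edge is horizontal and that the top vertex has mass $\mu$. Take
the rectangle $(1,1+b)\times(0,\mu/b)$ as the room of the top vertex, and attach the
plate to the middle of its left side. The subtrees rooted at the top vertex have
vertical root edges, and their drawings are bounded. For large $b$ they can be placed
on the upper side of the room, in disjoint vertical strips. This completes the
induction.

Under the vertical root edge of the whole tree put a rectangle of area $\mu_1$, and
under that the tube. The resulting block is a tree of rectangles glued along segments,
so it is simply connected. The same construction applies to $A^*$, and
Proposition~\ref{p:transfer} proves the theorem. \qed

\end{document}
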